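\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\def\<{\langle}
\def\>{\rangle}
\def\d{\,{\rm d}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cK{\mathcal{K}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\cD{\mathcal{D}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Rough transport noise prevents blow-up in the inviscid Boussinesq system and in axisymmetric Euler flows between two cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
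We show that rough Kraichnan transport noise, however weak, makes the 2D Boussinesq system without viscosity and without diffusivity globally well posed. For all bounded initial vorticity and buoyancy there is a pathwise unique strong solution, and with probability one its vorticity is bounded uniformly in time. This holds on the torus for every regularity exponent $\alpha<1/2$ of the noise, and in a channel with impermeable walls for small $\alpha$. The second case covers the axisymmetric 3D Euler equations with swirl between two cylinders, driven by Lie transport noise. No conservation law controls the vorticity of these systems, and without noise they form singularities in closely related domains. The proof combines a De Giorgi iteration with a lattice inequality, which exhibits an eddy viscosity depending on the size of the vorticity.
\end{abstract}

\section{Introduction}

The subject of this paper is the two-dimensional Boussinesq system with transport noise,
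\begin{equation}\label{Bous}
\begin{aligned}
&\d\omega+u\cdot\nabla\omega\d t+\circ\d W\cdot\nabla\omega=\partial_1\rho\d t,\qquad u=\nabla^\perp\Delta^{-1}\omega,\\
&\d\rho+u\cdot\nabla\rho\d t+\circ\d W\cdot\nabla\rho=0 .
\end{aligned}
\end{equation}
The unknowns are the vorticity $\omega$ and the buoyancy $\rho$. The random field $W$ is of Kraichnan type: it is divergence-free, Brownian in time, and H\"older continuous in space of any order below some $\alpha\in(0,1/2)$. Neither equation contains a dissipative term.

We prove that \eqref{Bous} has a unique global solution for all bounded data and every positive intensity of the noise. The argument tolerates walls and variable coefficients. It therefore applies to a class of three-dimensional Euler flows with vortex stretching, namely axisymmetric flows with swirl in the Taylor--Couette geometry.

\subsection{Motivations}

Away from the symmetry axis, the axisymmetric Euler equations have the structure of \eqref{Bous} with $W=0$, and the term $\partial_1\rho$ represents vortex stretching. Viscosity or diffusivity suffices for the global regularity of the Boussinesq system \cite{Chae,HouLi}. When both are absent, singularities form. Following the computations of Luo and Hou \cite{LuoHou}, Chen and Hou \cite{ChenHou} proved that the vorticity of smooth solutions can blow up on a solid wall, for the Boussinesq system in a half-plane and for the Euler equations in a cylinder. Elgindi and Pasqualotto \cite{ElgPas} obtained blow-up of $C^{1,\gamma}$ solutions without a wall. For discontinuous buoyancy, the Rayleigh--Taylor instability also produces non-unique weak solutions \cite{GebKol}.

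Whether a physically motivated noise can remove such singularities is one of the questions behind the theory of regularization by noise \cite{FGP}. The Euler equations with the Lie transport noise of Holm \cite{Holm} are locally well posed when the noise is smooth \cite{CFH}, and so is \eqref{Bous} \cite{AloBet}. For the 3D Navier--Stokes equations, transport noise prevents blow-up with high probability, provided it is chosen in terms of the size of the data \cite{FlaLuo,Agresti}. For the Euler equations, blow-up can be excluded almost surely by a superlinear It\^o noise \cite{BMX}, which is not of transport type.

A different mechanism appears when the noise is rough in space. Coghi and Maurelli \cite{CogMau} found that Kraichnan noise is coercive in negative Sobolev norms, and deduced uniqueness for the 2D Euler equations with unbounded vorticity. This anomalous regularization is now well understood for passive scalars \cite{GGM,DGP,Rowan}. It has been extended to active scalars on the plane \cite{BGM,BagGal,GLP} and, by Luo and Tang \cite{LuoTang}, on the torus. In these nonlinear results the transport structure supplies an a priori bound on the vorticity, and the noise then yields uniqueness and regularity. The closest work to ours is that of Jiao and Luo \cite{JiaoLuo}, who treat the Boussinesq system with zero viscosity but positive thermal diffusivity. There the diffusivity controls the source $\partial_1\rho$.

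For \eqref{Bous} no such bound is available. The source is only a distribution, and the smoothing effect of the noise is guaranteed only below a length scale which shrinks as the vorticity grows. The noise itself must therefore produce the a priori bound. This is the main step of the paper.

\subsection{Main results}

Let $\T=\R/2\pi\Z$. We work in two settings. In both, $\theta>0$ is an arbitrary intensity, and $W$ is built from coefficients $\theta_l\ge0$, $l\in\Z^2_0=\Z^2\setminus\{0\}$, as explained in Section \ref{sec-noise}.
\begin{itemize}
\item[(P)] The domain is $D=\T^2$. Here $0<\alpha<1/2$, $\theta_l=\theta_{-l}$, and $|l|^{1+\alpha}\theta_l\to\theta$ as $|l|\to\infty$.
\item[(C)] The domain is the channel $D=\T\times(0,\pi)$, and $W$ is tangent to its walls. Here $\theta_l=\theta|l|^{-1-\alpha}$ and $0<\alpha\le\alpha_0$, where $\alpha_0\in(0,1/4]$ is an absolute constant fixed in Appendix \ref{app-lattice}.
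\end{itemize}
Up to the normalization of the torus, (P) contains the noises of \cite{LuoTang}. To treat all our examples together, we consider the system
\begin{equation}\label{sys}
\begin{aligned}
&\d\omega+u\cdot\nabla\omega\d t+\circ\d W\cdot\nabla\omega=V\cdot\nabla f(\rho)\d t,\qquad u=\cK\omega,\\
&\d\rho+u\cdot\nabla\rho\d t+\circ\d W\cdot\nabla\rho=0 .
\end{aligned}
\end{equation}
We assume that $f\in C^\infty(\R)$, that $V$ is a vector field smooth up to the boundary, and that $\cK$ is an affine map, continuous from $L^p(D)$ to $W^{1,p}(D;\R^2)$ for every $2\le p<\infty$. The fields $V$ and $\cK\omega$ are required to be divergence-free and tangent to $\partial D$.

\begin{theorem}[Global well-posedness]\label{thm-main}
Assume {\rm(P)} or {\rm(C)}, and let $\omega_0,\rho_0\in L^\infty(D)$. Then \eqref{sys} has a bounded solution on $[0,\infty)$ in the sense of Definition \ref{def-sol}, adapted to the filtration of $W$. Bounded solutions are pathwise unique. Moreover, $\|\rho_t\|_{L^\infty}\le\|\rho_0\|_{L^\infty}$ and
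\begin{equation}\label{main-bound}
\E\sup_{t\ge0}\|\omega_t\|_{L^\infty}^q<\infty\qquad\text{for every }q<\infty .
\end{equation}
\end{theorem}

We stress that the noise is fixed before the data, and that no smallness is assumed.

\begin{corollary}[Boussinesq and Euler equations]\label{cor-main}
Theorem \ref{thm-main} applies to the following equations.
\begin{itemize}
\item[\rm(a)] The Boussinesq system \eqref{Bous}, on the torus and in the channel.
\item[\rm(b)] The axisymmetric 3D Euler equations with swirl in $\{r_0<r<r_1\}$, $0<r_0<r_1<\infty$, periodic in the axial direction, with the Lie transport noise described in Section \ref{sec-appl}.
\end{itemize}
In case {\rm(b)}, every axisymmetric initial velocity with bounded swirl $u_\varphi$ and bounded azimuthal vorticity $\omega_\varphi$ generates a unique global solution, and $\sup_{t\ge0}(\|\mathbf u_t\|_{L^\infty}+\|\omega_{\varphi,t}\|_{L^\infty})$ has moments of all orders.
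\end{corollary}

Write $U=(\omega,\rho)$. For $\kappa\in(0,1]$, let $U^\kappa$ solve \eqref{sys} with $\kappa\Delta\omega\d t$ and $\kappa\Delta\rho\d t$ added to the right-hand sides. In case (C) we impose Neumann conditions on $U^\kappa$.

\begin{theorem}[Inviscid limit, anomalous regularity and dissipation]\label{thm-limit}
In the situation of Theorem \ref{thm-main}, the following hold.
\begin{itemize}
\item[\rm(a)] The bound \eqref{main-bound} holds for $\omega^\kappa$, uniformly in $\kappa$. For every $T>0$, the random variables $\kappa^{-1/2}\|U^\kappa-U\|_{L^2((0,T)\times D)}$ are bounded in probability.
\item[\rm(b)] Let $\bar U$ be the spatial average of $U_0$ and let $0\le s<1-\alpha$. Almost surely,
\[
\int_0^\infty\|U_t-\bar U\|_{H^s}^2\d t<\infty\qquad\text{and}\qquad\lim_{t\to\infty}\|U_t-\bar U\|_{L^2}=0 .
\]
\end{itemize}
\end{theorem}

Here is the idea of the proof. As long as $|\omega|\le M$, the noise dominates the drift below a length scale $\eps$, which is roughly $M^{-1/(2-2\alpha)}$. It then acts as an eddy viscosity of size $\eps^{2\alpha}$. With such a viscosity, a bounded buoyancy should only be able to create vorticity of size $\eps^{-2\alpha}\approx M^{\alpha/(1-\alpha)}$. For $\alpha<1/2$ this is much smaller than $M$, so the vorticity should never reach a large level $M$.

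The eddy viscosity is visible only in quadratic quantities and in expectation (Proposition \ref{prop-filter}). To reach an $L^\infty$ bound, we apply it to bounded truncations of $\omega/M+\rho^2/4$, and to their products with $\rho$. These two families localize the buoyancy on the level sets of the vorticity. The source at one level is then controlled by the $H^{1/2}$ norms at the previous level, and a De Giorgi iteration closes (Theorem \ref{thm-DG}).

Several tools come from earlier work. The description of the noise through the energy spectrum on the lattice follows \cite{LTZ,Rowan,LuoTang}, and the diagonal part of our lattice inequality is a relative of the computations in \cite{CogMau,GGM}. Balances for a filtered energy, with the drift handled as in \cite{DucRob}, are used in \cite{DGP,GLP}. The paper \cite{GLP} also applies anomalous regularization to powers of the solution, for sources in Lebesgue spaces. For De Giorgi's method with nonlocal dissipation and with noise, see \cite{CafVas,HWW}. The joint truncations, the self-consistent bound on the vorticity, and the lattice inequality in the presence of walls are, to our knowledge, new.

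\begin{remark}
We do not claim that the solutions are smooth. In particular, in Corollary \ref{cor-main}(b) the bound concerns $\mathbf u$ and $\omega_\varphi$, and not the gradient of the swirl, which is transported by a rough field. We do not treat domains containing the axis, flows without symmetry, or $\alpha\ge1/2$. The restriction $\alpha\le\alpha_0$ in the channel is used only in Appendix \ref{app-lattice}, and we do not know whether it is needed.
\end{remark}

Section \ref{sec-prelim} introduces the noise and the viscous system. The a priori estimates are proved in Section \ref{sec-anom}, the two theorems in Section \ref{sec-exist}, and Corollary \ref{cor-main} in Section \ref{sec-appl}. Appendix \ref{app-tools} contains elementary estimates, and Appendix \ref{app-lattice} the lattice inequality.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation and functional setting}

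The torus $\T^2$ carries the normalized Lebesgue measure. We write $e_k(x)=e^{{\rm i}k\cdot x}$, $\hat z(k)$ for the Fourier coefficients, $\|\cdot\|$ for the $L^2$ norm, and $|z|_s^2=\sum_k|k|^{2s}|\hat z(k)|^2$. Put $k^\perp=(-k_2,k_1)$ and $k^*=(k_1,-k_2)$.

In case (C) we extend scalars to $\T^2$ by $z(x^*)=z(x)$, and vector fields by $v(x^*)=v(x)^*$. All scalar functions, including test functions, are then understood to be even in $x_2$. In both cases $V$ is bounded and divergence-free on $\T^2$, and $\cK$ maps $L^p(\T^2)$ continuously into the divergence-free fields of $W^{1,p}(\T^2)$.

For $0<\eps\le1$ define
\[
G_\eps=(1-\eps^2\Delta)^{-(1-\alpha)},\qquad [z]_\eps^2=\sum_k\frac{\eps^2|k|^2}{1+\eps^2|k|^2}\,|\hat z(k)|^2 .
\]
Comparing symbols and using $0<\alpha<1/2$, we find
\begin{equation}\label{G-basic}
\|z\|^2\le\<z,G_\eps z\>+[z]_\eps^2,\qquad \|\nabla G_\eps z\|\le\eps^{-1}[z]_\eps .
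\end{equation}

After rescaling $\rho$ and changing $f$, we may assume that $\|\rho_0\|_{L^\infty}\le1$. Constants $C,c>0$ may depend on the noise, on $V,f,\cK$ and on fixed exponents. They never depend on $\kappa$.

\subsection{Choice of noise}\label{sec-noise}

Let $\tilde B^l$, $l\in\Z_0^2$, be complex Brownian motions on a filtered probability space satisfying the usual conditions, with $\overline{\tilde B^l}=\tilde B^{-l}$ and $[\tilde B^l,\tilde B^m]_t=2t\,\delta_{l,-m}$. We set
\[
W_t=\sum_{l\in\Z_0^2}\theta_l\,\sigma_l\,B^l_t,\qquad \sigma_l=\frac{\nabla^\perp e_l}{|l|},\qquad
B^l=\begin{cases}\tilde B^l&\text{in case (P)},\\ (\tilde B^l-\tilde B^{l^*})/\sqrt2&\text{in case (C)}.\end{cases}
\]
In case (C) the stream function of $W$ is odd in $x_2$. Hence $W(x^*)=W(x)^*$, and $W$ is tangent to the walls.

The It\^o--Stratonovich corrector is $L=\dv(a\nabla\,\cdot\,)$, where $a(x)=\frac12\E[W_1(x)\otimes W_1(x)]$ is bounded. If $\phi$ is a trigonometric polynomial, then $L\phi\in L^2$. This is clear in case (P), where $a$ is constant. For case (C), see \eqref{L-coef}.

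Given a divergence-free field $u$ and $\kappa\ge0$, we write
\[
\cT^\kappa_uz=\dv F+h
\]
to mean that $z$ is adapted and that, for every trigonometric polynomial $\phi$, almost surely for all $t$,
\[
\<z_t,\phi\>=\<z_0,\phi\>+\int_0^t\Big(\<z,u\cdot\nabla\phi+L\phi+\kappa\Delta\phi\>-\<F,\nabla\phi\>+\<h,\phi\>\Big)\d r+\int_0^t\<z\nabla\phi,\d W\> .
\]

\begin{definition}\label{def-sol}
A bounded solution of \eqref{sys} is an adapted process $U=(\omega,\rho)$, weakly continuous in $L^2$, such that $\sup_{t\le T}\|U_t\|_{L^\infty}<\infty$ almost surely for every $T$, and
\[
\cT^0_u\omega=\dv(Vf(\rho)),\qquad \cT^0_u\rho=0,\qquad u=\cK\omega .
\]
\end{definition}

Let $\beta$ be a real, radial, finitely supported symbol, and let $\beta(\nabla)$ be the corresponding Fourier multiplier. In It\^o's formula for $\<z,\beta(\nabla)z\>$, the noise contributes the drift
\[
\cQ_\beta(z)=2\<z,L\beta(\nabla)z\>+\E\big\<\dv(W_1z),\beta(\nabla)\dv(W_1z)\big\>,\qquad z\in L^2 .
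\]
Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Let
\[
m_{\eps,\Lambda}(k)=(1+\eps^2|k|^2)^{\alpha-1}\chi(|k|^2/\Lambda^2),\qquad\Lambda\ge1/\eps .
\]
The next inequality, proved in Appendix \ref{app-lattice}, is the only place where the roughness of $W$ is used.

\begin{proposition}[Lattice inequality]\label{prop-lattice}
There are $\eps_0\in(0,1]$ and $c_*>0$ such that, for $\eps\le\eps_0$ and $z\in L^2$,
\[
\sup_{\Lambda\ge1/\eps}|\cQ_{m_{\eps,\Lambda}}(z)|\le C_\eps\|z\|^2,\qquad
\lim_{\Lambda\to\infty}\cQ_{m_{\eps,\Lambda}}(z)\le-c_*\,\eps^{2\alpha-2}[z]_\eps^2 .
\]
\end{proposition}

\subsection{The viscous system}

For $\kappa\in(0,1]$ consider
\begin{equation}\label{visc}
\cT^\kappa_u\omega=V\cdot\nabla f(\rho),\qquad\cT^\kappa_u\rho=0,\qquad u=\cK\omega .
\end{equation}

\begin{proposition}\label{prop-visc}
For bounded data, \eqref{visc} has a global strong solution $U=U^\kappa$, unique among those with $|\rho|\le1$ and paths in $C([0,T];L^2)\cap L^2(0,T;H^1)$ for all $T$. Its norm in this space is bounded by a deterministic constant depending on $\kappa$ and $T$. Moreover, $\omega\in C([0,T];L^p)$ for all $p<\infty$. If $\Phi\in C^2(\R^2)$ has bounded second derivatives, then
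\begin{equation}\label{chain}
\cT^\kappa_u\,\Phi(U)=\partial_\omega\Phi(U)\,V\cdot\nabla f(\rho)-\kappa\sum_{i=1}^2D^2\Phi(U)[\partial_iU,\partial_iU].
\end{equation}
\end{proposition}

\begin{proof}
These facts are standard, and we recall the reasons. Modify $f$ outside $[-1,1]$ so that it has compact support. In the $L^2$ balance the martingale vanishes, and the quadratic variation is compensated by $L$. Galerkin approximations therefore obey deterministic bounds in $L^\infty L^2\cap L^2H^1$. The same cancellation holds for the difference of two solutions, and
\[
|\<(u-u')\cdot\nabla U',U-U'\>|\le C\|U-U'\|\,\|U'\|_{H^1}\|\nabla(U-U')\| .
\]
Existence and uniqueness follow as for the 2D Navier--Stokes equations with transport noise \cite[Chapter 3]{FlaLuongo}.

To get \eqref{chain}, mollify in space, apply It\^o's formula, and remove the mollification using $U\in L^2H^1$, as in \cite[Appendix A]{DHV}. The terms containing $D^2\Phi$ and $a$ cancel.

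Now test \eqref{chain} with $\phi=1$. A convex $\Phi(\rho)$ vanishing exactly on $[-1,1]$ gives $|\rho|\le1$. For a convex $\Phi(\omega)$, integration by parts and Young's inequality give $\frac{\rm d}{{\rm d}t}\int\Phi(\omega)\le C\kappa^{-1}\int\Phi''(\omega)$. Approximating $|\omega|^q$, we see that $\omega$ is bounded in every $L^q$, $q<\infty$, on $[0,T]$. Continuity in $L^p$ follows by interpolation.
\end{proof}

\section{Anomalous regularization}\label{sec-anom}

Throughout the rest of the paper we fix
\[
s\in(\tfrac12,1-\alpha),\qquad p\in(2,\infty)\quad\text{such that}\quad\gamma:=1-\tfrac2p>4\alpha-1 .
\]
Both choices are possible because $\alpha<1/2$.

\subsection{The filtered energy}

\begin{proposition}\label{prop-filter}
There is $c_0>0$ with the following property. Let $\kappa\ge0$ and $\eps\le\eps_0$, and let $\tau$ be a bounded stopping time. Suppose that on $[0,\tau]$ we have $\cT^\kappa_uz=\dv F+h$, that $\|z_t\|$ is bounded by a deterministic constant, and that
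\begin{equation}\label{small}
\|u_t\|_{C^\gamma}\,\eps^{1+\gamma-2\alpha}\le c_0 .
\end{equation}
Assume that $F$ is square integrable on $\Omega\times(0,\tau)\times\T^2$. Assume also that either $h$ is square integrable there, or $h$ is integrable and $z$ is bounded. Then
\begin{multline}\label{filter}
\E\<z_\tau,G_\eps z_\tau\>+\frac{c_*}2\,\eps^{2\alpha-2}\,\E\int_0^\tau[z]_\eps^2\d t\\
\le\E\<z_0,G_\eps z_0\>+C\eps^{-2\alpha}\,\E\int_0^\tau\|F\|^2\d t+2\,\E\int_0^\tau|\<G_\eps z,h\>|\d t .
\end{multline}
\end{proposition}

\begin{proof}
Let $G^\Lambda$ be the multiplier with symbol $m_{\eps,\Lambda}$. The quantity $\<z,G^\Lambda z\>$ involves finitely many modes, so It\^o's formula applies, and its martingale part has mean zero. Dropping the nonpositive viscous term, we obtain
\[
\E\<z_\tau,G^\Lambda z_\tau\>\le\E\<z_0,G^\Lambda z_0\>+\E\int_0^\tau\Big(\cQ_{m_{\eps,\Lambda}}(z)+2\<uz-F,\nabla G^\Lambda z\>+2\<G^\Lambda z,h\>\Big)\d t .
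\]
Let $\Lambda\to\infty$. By \eqref{G-basic}, $\nabla G^\Lambda z\to\nabla G_\eps z$ boundedly in $L^2$. If $z$ is bounded, then $G_\eps z$ is continuous and $G^\Lambda z\to G_\eps z$ boundedly and uniformly. Together with Proposition \ref{prop-lattice}, this allows dominated convergence in every term.

The noise contributes at most $-c_*\eps^{2\alpha-2}[z]_\eps^2$. For small $c_0$, Lemma \ref{lem-flux} and \eqref{small} give
\[
2|\<uz,\nabla G_\eps z\>|\le C\|u\|_{C^\gamma}\eps^{\gamma-1}[z]_\eps^2\le\frac{c_*}4\eps^{2\alpha-2}[z]_\eps^2 .
\]
Finally, by \eqref{G-basic},
\[
2|\<F,\nabla G_\eps z\>|\le2\eps^{-1}[z]_\eps\|F\|\le\frac{c_*}4\eps^{2\alpha-2}[z]_\eps^2+C\eps^{-2\alpha}\|F\|^2 .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor-Hs}
Under the assumptions of Proposition \ref{prop-filter} with $F=0$,
\[
\E\int_0^\tau|z|_s^2\d t\le C\eps^{-2\alpha}\Big(\E\|z_0\|^2+\sup_{r\le\eps}\E\int_0^\tau|\<G_rz,h\>|\d t\Big).
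\]
\end{corollary}

\begin{proof}
Let $N$ be the quantity in brackets. Condition \eqref{small} persists when $\eps$ is replaced by $r\le\eps$, so $\E\int_0^\tau[z]_r^2\d t\le Cr^{2-2\alpha}N$. Treating the modes $|k|\le1/\eps$ and $1<r|k|\le2$ separately, we get
\[
|z|_s^2\le2\eps^{-2}[z]_\eps^2+8\sum_{r\in\{\eps,\eps/2,\eps/4,\dots\}}r^{-2s}[z]_r^2 .
\]
The claim follows because $s<1-\alpha$.
\end{proof}

The factor $\eps^{-2\alpha}$ is the inverse of the eddy viscosity. Note that it does not depend on the length of the time interval.

\subsection{Estimates below a given level}

In the rest of this section, $U=(\omega,\rho)$ is the solution of \eqref{visc}. For $M\ge1$ let
\[
T_M=\inf\{t\ge0:\|\omega_t\|_{L^p}\ge2M\}.
\]
If $\|\omega_0\|_{L^\infty}\le M$, then $\|u\|_{C^\gamma}\le CM$ on $[0,T_M]$ by Morrey's embedding. Thus \eqref{small} holds on this interval with
\[
\eps=c_1M^{-1/(1+\gamma-2\alpha)}\le\eps_0,
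\]
where $c_1$ is a small constant. The small parameter of our argument is
\begin{equation}\label{eta}
\eta:=\frac{\eps^{-2\alpha}}M=c_1^{-2\alpha}M^{-\delta},\qquad\delta=\frac{1+\gamma-4\alpha}{1+\gamma-2\alpha}>0 .
\end{equation}
From now on $M$ is so large that $\eta\le1$ and $\|\omega_0\|_{L^\infty}\le M/2$.

\begin{lemma}\label{lem-base}
For every stopping time $\tau\le T_M$,
\[
\E\int_0^\tau\big(|\omega/M|_s^2+|\rho|_s^2\big)\d t\le C\eps^{-2\alpha},\qquad
\kappa\,\E\int_0^\tau\big(\|\nabla\omega/M\|^2+\|\nabla\rho\|^2\big)\d t\le C .
\]
\end{lemma}

\begin{proof}
By monotone convergence we may take $\tau$ bounded. Then $X_\omega=\E\int_0^\tau|\omega/M|_s^2\d t$ and $X_\rho=\E\int_0^\tau|\rho|_s^2\d t$ are finite. Corollary \ref{cor-Hs} gives $X_\rho\le C\eps^{-2\alpha}$. By Lemma \ref{lem-tools},
\begin{equation}\label{source}
|\<G_r\omega,V\cdot\nabla f(\rho)\>|+|\<\omega,V\cdot\nabla f(\rho)\>|\le C|\omega|_{1/2}|\rho|_{1/2}\le C|\omega|_s|\rho|_s .
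\end{equation}
Applied to $z=\omega/M$, the corollary therefore yields $X_\omega\le C\eps^{-2\alpha}+C\eta\,(X_\omega X_\rho)^{1/2}$. Hence $X_\omega\le C\eps^{-2\alpha}$.

The second estimate follows from the $L^2$ balances contained in \eqref{chain}. Indeed, by \eqref{source} the expected contribution of the source to $\|\omega/M\|^2$ is at most $CM^{-1}(X_\omega X_\rho)^{1/2}\le C\eta$.
\end{proof}

\subsection{A uniform bound on the vorticity}

\begin{theorem}\label{thm-DG}
For every integer $J\ge1$ there is $C_J$ such that, for all large $M$ and all $\kappa\in(0,1]$,
\[
\P\Big(\sup_{t\ge0}\|\omega_t\|_{L^\infty}>M\Big)\le C_JM^{-\delta J}.
\]
\end{theorem}

\begin{proof}
\textbf{Step 1: truncations.} Fix a smooth function $\zeta$ with $\zeta=0$ on $(-\infty,-1]$, $\zeta=1$ on $[1,\infty)$ and $\zeta'>0$ on $(-1,1)$. Put $S(\xi)=\int_{-\infty}^\xi\zeta(2y)\d y$. For $n\ge1$ define
\[
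v=\frac\omega M+\frac{\rho^2}4,\qquad \xi_n=4^n(v-1),\qquad Z_n=\big(\zeta(\xi_n),\,\zeta(\xi_n)\rho\big),\qquad Y_n=\int_{\T^2}S(\xi_n)\d x .
\]
The process $Y_n$ is continuous. Since $v\le3/4$ at time zero, $Z_n$ and $Y_n$ vanish initially. By \eqref{chain},
\begin{equation}\label{xi-eq}
\cT^\kappa_u\xi_n=4^n\Big(M^{-1}V\cdot\nabla f(\rho)-\frac\kappa2|\nabla\rho|^2\Big).
\end{equation}

Let $A\in C^1(\R)$ vanish on $(-\infty,-3/4]$ and be constant on $[3/4,\infty)$, and let $\psi\in C^1([-1,1])$. We claim that
\begin{equation}\label{lip}
|A(\xi_n)\psi(\rho)|_{1/2}\le C_{A,\psi}\,|Z_n|_{1/2},
\end{equation}
with a constant independent of $n$. Since $\zeta'\ge c$ on $[-3/4,3/4]$, we can write $A=\tilde A\circ\zeta$, where $\tilde A$ is Lipschitz on $[0,1]$ and vanishes near $0$. The function $\Theta(y_1,y_2)=\tilde A(y_1)\psi(y_2/y_1)$ is then Lipschitz on the triangle $|y_2|\le y_1\le1$, and $A(\xi_n)\psi(\rho)=\Theta(Z_n)$. Lemma \ref{lem-tools}(i) gives \eqref{lip}.

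Next choose a smooth $A_*$ with $A_*=0$ on $(-\infty,-3/4]$ and $A_*=1$ on $[-1/2,\infty)$. On $\{\xi_n>-1/2\}$ we have $\nabla f(\rho)=\nabla(A_*(\xi_n)f(\rho))$. By \eqref{lip} and Lemma \ref{lem-tools}(ii), any $\phi\in H^1$ that vanishes on $\{\xi_n\le-1/2\}$ satisfies
\begin{equation}\label{loc-source}
|\<\phi,V\cdot\nabla f(\rho)\>|\le C|\phi|_{1/2}|Z_n|_{1/2}.
\end{equation}

\textbf{Step 2: passing to the next level.} Let $\tau\le T_M$ be a bounded stopping time, and set
\[
P_n=\frac{4^n}M\,\E\int_0^\tau|Z_n|_{1/2}^2\d t .
\]
We show that
\begin{equation}\label{step}
\E Y_n(\tau)\le CP_n,\qquad\E\int_0^\tau|Z_{n+1}|_s^2\d t\le C\eps^{-2\alpha}P_n .
\end{equation}
Apply the chain rule to $S(\xi_n)$ and integrate in space. By \eqref{xi-eq},
\[
Y_n(\tau)+\kappa\int_0^\tau\!\!\int\Big(S''(\xi_n)|\nabla\xi_n|^2+\frac{4^n}2S'(\xi_n)|\nabla\rho|^2\Big)\d x\d t=\frac{4^n}M\int_0^\tau\<\zeta(2\xi_n),V\cdot\nabla f(\rho)\>\d t .
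\]
By \eqref{loc-source} and \eqref{lip}, the expectation of the right-hand side is at most $CP_n$. This is the first estimate in \eqref{step}. Since $S'$ and $S''$ are bounded below on $[-1/4,1/4]$, we also get
\begin{equation}\label{diss}
\E\int_0^\tau\!\!\int H_n\d x\d t\le CP_n,\qquad H_n:=\kappa\,\mathbf 1_{\{|\xi_n|\le1/4\}}\big(|\nabla\xi_n|^2+4^n|\nabla\rho|^2\big).
\end{equation}

A component of $Z_{n+1}$ has the form $z=\zeta(4\xi_n)\psi(\rho)$, with $\psi(\rho)=1$ or $\psi(\rho)=\rho$. As $\psi''=0$, the chain rule and \eqref{xi-eq} give $\cT^\kappa_uz=h_1+h_2$, where
\[
|h_1|\le CH_n,\qquad h_2=\frac{4^{n+1}}M\,\zeta'(4\xi_n)\psi(\rho)\,V\cdot\nabla f(\rho).
\]
For every $r$ we have $|G_rz|\le1$, because $G_r$ is the convolution with a probability density. Thus $|\<G_rz,h_1\>|\le C\int H_n$.

For $h_2$ we use \eqref{loc-source} with $\phi=(G_rz)\,\zeta'(4\xi_n)\psi(\rho)$. By the product rule of Lemma \ref{lem-tools}(i), the bound $|G_rz|_{1/2}\le|z|_{1/2}$ and \eqref{lip}, we have $|\phi|_{1/2}\le C|Z_n|_{1/2}$. Hence $|\<G_rz,h_2\>|\le C4^nM^{-1}|Z_n|_{1/2}^2$. Corollary \ref{cor-Hs} and \eqref{diss} now yield the second estimate in \eqref{step}.

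\textbf{Step 3: iteration.} Let $K=4^{1/(s-1/2)}$ and $\tau_n=\inf\{t:Y_n(t)\ge K^{-n}\}$. For $T>0$ and $J'\ge J$, take
\[
\tau=T\wedge T_M\wedge\min_{J\le n\le J'}\tau_n .
\]
The function $Z_1$ is a Lipschitz function of $(\omega/M,\rho)$, so Lemma \ref{lem-base} gives $P_1\le C\eta$. From \eqref{step} and $|\cdot|_{1/2}\le|\cdot|_s$ we obtain $P_{n+1}\le C4^n\eta P_n$ for every $n$.

For $J\le n\le J'$ this can be improved. The function $Z_{n+1}$ vanishes outside $\{\xi_n>-1/4\}$. On $[0,\tau]$, this set has measure at most $Y_n/S(-1/4)\le CK^{-n}$. By Lemma \ref{lem-tools}(iii),
\[
|Z_{n+1}|_{1/2}^2\le C4^{-n}|Z_{n+1}|_s^2,\qquad\text{and therefore}\qquad P_{n+1}\le C_2\,\eta P_n ,
\]
where $C_2$ does not depend on $n,J,J',T$. Altogether, $P_n\le C_J(C_2\eta)^n$ for $n\le J'$.

If $\tau=\tau_n$, then $Y_n(\tau)=K^{-n}$. Take $M$ so large that $KC_2\eta\le1/2$. By \eqref{step} and Markov's inequality,
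\[
\P\Big(\min_{J\le n\le J'}\tau_n\le T\wedge T_M\Big)\le\sum_{n=J}^{J'}CK^nP_n\le C_J\,\eta^J .
\]

\textbf{Step 4: conclusion.} Let $J'\to\infty$. Outside an event of probability at most $C_J\eta^J$, we have $Y_n(t)<K^{-n}$ for all $n\ge J$ and all $t\le T\wedge T_M$. Since $Y_n\ge S(0)\,|\{v\ge1\}|$, this forces $v<1$ almost everywhere, and hence $\omega\le M$.

The same argument applies to $v=-\omega/M+\rho^2/4$. Thus, outside an event of probability at most $2C_J\eta^J$, we have $\|\omega_t\|_{L^\infty}\le M$ on $[0,T\wedge T_M]$. But $\|\omega_{T_M}\|_{L^p}=2M$ whenever $T_M$ is finite, so $T_M>T$ there. Let $T\to\infty$ and recall \eqref{eta}.
\end{proof}

\section{Existence and pathwise uniqueness}\label{sec-exist}

\subsection{Comparison of two solutions}

\begin{lemma}\label{lem-stab}
Let $\kappa,\kappa'\in[0,1]$. Let $U,U'$ be solutions with viscosities $\kappa,\kappa'$, with the same noise and the same bounded datum. For zero viscosity we mean any bounded solution of \eqref{sys}. For large $M$, put $\tau=\inf\{t:\|U_t\|_{L^\infty}+\|U'_t\|_{L^\infty}>M\}$. Then
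\[
\E\int_0^{T\wedge\tau}\|U-U'\|^2\d t\le C_{M,T}\,(\kappa+\kappa').
\]
\end{lemma}

\begin{proof}
By lower semicontinuity, both solutions are bounded by $M$ on $[0,\tau]$. The difference $z=U-U'$ satisfies $\cT^0_uz=\dv F$, where the two components of $F$ are
\begin{align*}
F^\omega&=-(u-u')\omega'+V\big(f(\rho)-f(\rho')\big)+\kappa\nabla\omega-\kappa'\nabla\omega',\\
F^\rho&=-(u-u')\rho'+\kappa\nabla\rho-\kappa'\nabla\rho' .
\end{align*}
Terms with zero viscosity are omitted. Since $\|u-u'\|\le C\|z\|$, Lemma \ref{lem-base} and \eqref{G-basic} give, for every $\eps\le1$,
\[
\E\int_0^{t\wedge\tau}\|F\|^2\d r\le C_M\,\E\int_0^{t\wedge\tau}\big(\<z,G_\eps z\>+[z]_\eps^2\big)\d r+C_M(\kappa+\kappa').
\]
Here $C_M$ does not depend on $\eps$. Insert this into \eqref{filter}. Because $\alpha<1/2$, we can choose $\eps=\eps(M)\le\eps_0$ so small that \eqref{small} holds and $CC_M\eps^{-2\alpha}\le\frac{c_*}4\eps^{2\alpha-2}$. The term $[z]_\eps^2$ is then absorbed by the left-hand side. Gr\"onwall's lemma bounds both $\E\<z_{t\wedge\tau},G_\eps z_{t\wedge\tau}\>$ and $\E\int_0^{t\wedge\tau}[z]_\eps^2\d r$ by $C_{M,T}(\kappa+\kappa')$ for $t\le T$. We conclude by \eqref{G-basic}.
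\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Pathwise uniqueness is the case $\kappa=\kappa'=0$ of Lemma \ref{lem-stab}, since $\tau\to\infty$ almost surely as $M\to\infty$.

By Theorem \ref{thm-DG}, all moments of $\sup_{t\ge0}\|U^\kappa_t\|_{L^\infty}$ are bounded uniformly in $\kappa$. Together with Lemma \ref{lem-stab}, this shows that $U^\kappa$ is Cauchy in probability in $L^2((0,T)\times\T^2)$ as $\kappa\to0$. By uniform integrability, it converges in $L^2(\Omega\times(0,T)\times\T^2)$ to a limit $U$, for every $T$.

Every integral in the weak formulation converges in probability, locally uniformly in time. For the stochastic integral this follows from Doob's inequality. Along a sequence $\kappa_i\to0$, all Fourier coefficients of $U^{\kappa_i}$ therefore converge almost surely, locally uniformly in time. Their limits define a version of $U$ which is adapted to $W$, has continuous Fourier coefficients, and satisfies the equations of Definition \ref{def-sol}.

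For this version, $\|\omega_t\|_{L^\infty}\le\liminf_i\|\omega_t^{\kappa_i}\|_{L^\infty}$ for all $t$, and likewise for $\rho$. The bound on $\rho$ follows from the maximum principle for $\rho^\kappa$, and Fatou's lemma gives \eqref{main-bound}. In particular $U$ is weakly continuous in $L^2$, so it is a bounded solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-limit}]
Part (a) follows from Theorem \ref{thm-DG} and Lemma \ref{lem-stab} with $\kappa'=0$.

For (b) it suffices to take $s\in(1/2,1-\alpha)$. Spatial averages are conserved. Let $I^\kappa=\int_0^\infty|U^\kappa|_s^2\d t$. By Lemma \ref{lem-base} and Theorem \ref{thm-DG},
\[
\P(I^\kappa>\lambda)\le\P(T_M<\infty)+CM^3/\lambda\le CM^{-\delta}+CM^3/\lambda .
\]
So $I^\kappa$ is bounded in probability, and $I:=\liminf_iI^{\kappa_i}$ is almost surely finite. The first claim follows from Fatou's lemma.

Write $(\tilde\omega,\tilde\rho)=U^\kappa-\bar U$. Since $\|\tilde\rho_t\|$ is nonincreasing, $\|\tilde\rho_t\|^2\le I^\kappa/t$. For $t\ge4$, interpolation then gives
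\[
\int_{t-\sqrt t}^t|\tilde\rho|_{1/2}^2\d r\le\big(2I^\kappa t^{-1/2}\big)^{1-\frac1{2s}}(I^\kappa)^{\frac1{2s}} .
\]
By \eqref{chain} and \eqref{source}, $\|\tilde\omega_t\|^2\le\|\tilde\omega_r\|^2+C\int_r^t|\tilde\omega|_{1/2}|\tilde\rho|_{1/2}\d r'$. Averaging over $r\in[t-\sqrt t,t]$, we find $\|\tilde\omega_t\|^2\le CI^\kappa t^{-c}$ for some $c\in(0,1)$. Passing to the limit yields $\|U_t-\bar U\|^2\le CI\,t^{-c}$ for all $t\ge4$.
\end{proof}

\section{Boussinesq and axisymmetric Euler equations}\label{sec-appl}

We now prove Corollary \ref{cor-main} by writing each equation in the form \eqref{sys}.

On the torus, \eqref{Bous} corresponds to $V=(1,0)$, $f(\rho)=\rho$ and $\cK\omega=\nabla^\perp\Delta^{-1}(\omega-\hat\omega(0))$.

In the channel, let $\mathsf A$ be a smooth, uniformly positive definite matrix field. Define $\cK\omega=\nabla^\perp\Psi$ by
\begin{equation}\label{BS}
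\dv(\mathsf A\nabla\Psi)=\omega,\quad\Psi|_{x_2=0}=0,\quad\Psi|_{x_2=\pi}\text{ constant},\quad\int_{\{x_2=0\}}(\mathsf A\nabla\Psi)_2\d x_1=\Gamma_0 .
\end{equation}
The number $\Gamma_0$ fixes the circulation along the lower wall, which Kelvin's theorem prescribes from the initial velocity. The solution of \eqref{BS} is the Dirichlet solution plus a multiple of the $\mathsf A$-harmonic function with boundary values $0$ and $1$. The latter has nonzero circulation, so the multiple is a continuous affine function of $\omega\in L^2$. Elliptic $W^{2,p}$ estimates show that $\cK$ satisfies our assumptions. The choice $\mathsf A=I$, $V=(1,0)$, $f(\rho)=\rho$ completes part (a).

For part (b), use cylindrical coordinates $(r,\varphi,z)$ on $\{r_0<r<r_1\}$, with period $\ell$ in $z$. The Euler equations with Lie transport noise \cite{Holm,CFH} read
\begin{equation}\label{SALT}
\d\boldsymbol\omega+[\mathbf u,\boldsymbol\omega]\d t+[\circ\d\mathbf W,\boldsymbol\omega]=0,\qquad\boldsymbol\omega=\operatorname{curl}\mathbf u,\qquad\dv\mathbf u=0,
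\end{equation}
where $[\mathbf a,\mathbf b]=\mathbf a\cdot\nabla\mathbf b-\mathbf b\cdot\nabla\mathbf a$ and $\mathbf u$ is tangent to the walls. Set
\[
x_1=\lambda_1z,\qquad x_2=\lambda_2\frac{r^2-r_0^2}2,\qquad\lambda_1=\frac{2\pi}\ell,\qquad\lambda_2=\frac{2\pi}{r_1^2-r_0^2}.
\]
These coordinates map the meridional section onto the channel, and the volume element onto a multiple of ${\rm d}x\d\varphi$. Given the noise $W=(W^{(1)},W^{(2)})$ of case (C), we take
\[
\mathbf W=\lambda_1^{-1}W^{(1)}\mathbf e_z+(\lambda_2r)^{-1}W^{(2)}\mathbf e_r .
\]
This field is axisymmetric, divergence-free and tangent to both cylinders.

For an axisymmetric $\mathbf u$, put $\rho=ru_\varphi$, $\omega=\omega_\varphi/r$ and $u=(\lambda_1u_z,\lambda_2ru_r)$. The vorticity two-form equals
\[
(\lambda_1\lambda_2)^{-1}\omega\d x_1\wedge{\rm d}x_2+{\rm d}\rho\wedge{\rm d}\varphi .
\]
Since $W$ preserves area, the Lie derivative along $\mathbf W$ acts on this form by transporting the scalars $\omega$ and $\rho$. The deterministic part of \eqref{SALT} is the classical system $D_t\rho=0$, $D_t\omega=r^{-4}\partial_z(\rho^2)$. Thus the axisymmetric form of \eqref{SALT} is \eqref{sys}, with the law \eqref{BS} and
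\[
\mathsf A=\operatorname{diag}\Big(\frac{\lambda_1}{\lambda_2r^2},\frac{\lambda_2}{\lambda_1}\Big),\qquad V=(\lambda_1r^{-4},0),\qquad f(\rho)=\rho^2 .
\]
For rough $\mathbf W$, we take this system as the meaning of \eqref{SALT} for axisymmetric flows. The field $V$ is divergence-free and tangent to the walls, so Theorem \ref{thm-main} applies. Since $r_0\le r\le r_1$, we have $\|\mathbf u\|_{L^\infty}+\|\omega_\varphi\|_{L^\infty}\le C(1+\|\omega\|_{L^\infty}+\|\rho\|_{L^\infty})$. This proves part (b).\hfill$\square$

\appendix

\section{Analysis tools}\label{app-tools}

\begin{lemma}\label{lem-tools}
Let $0<\sigma<1$ and $1/2<s<1$.
\begin{itemize}
\item[\rm(i)] If $\Theta$ is Lipschitz on the range of $Z$, then $|\Theta(Z)|_\sigma\le\operatorname{Lip}(\Theta)|Z|_\sigma$. Moreover, $|yz|_\sigma\le\|y\|_{L^\infty}|z|_\sigma+\|z\|_{L^\infty}|y|_\sigma$.
\item[\rm(ii)] For $y,z\in H^1$, one has $|\<y,V\cdot\nabla z\>|\le\|V\|_{L^\infty}|y|_{1/2}|z|_{1/2}$.
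\item[\rm(iii)] If $Z$ vanishes outside a set of measure $\mu$, then $|Z|_{1/2}^2\le C\mu^{s-1/2}|Z|_s^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from $|z|_\sigma^2=c_\sigma\int_{\R^2}\|z(\cdot+h)-z\|^2|h|^{-2-2\sigma}\d h$.

In (ii), $\dv V=0$ allows us to subtract the averages of $y$ and $z$. The form is bounded by $\|V\|_{L^\infty}\|y\|\,|z|_1$ and by $\|V\|_{L^\infty}|y|_1\|z\|$, and we interpolate.

In (iii) we may assume $\mu\le1/18$. Since $|\hat Z(k)|^2\le\mu\|Z\|^2$, for $N\ge1$ we have $\|Z\|^2\le9N^2\mu\|Z\|^2+N^{-2s}|Z|_s^2$. The choice $N^2=1/(18\mu)$ gives $\|Z\|^2\le C\mu^s|Z|_s^2$. Interpolation between $L^2$ and $H^s$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem-flux}
The operator $G_\eps$ is the convolution with a probability density. For divergence-free $u\in C^\gamma$ and $z\in L^2$,
\[
|\<uz,\nabla G_\eps z\>|\le C\|u\|_{C^\gamma}\,\eps^{\gamma-1}[z]_\eps^2 .
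\]
\end{lemma}

\begin{proof}
The kernel of $G_\eps$ on $\R^2$ is $g_\eps=\eps^{-2}g(\cdot/\eps)$, where $g=\Gamma(1-\alpha)^{-1}\int_0^\infty t^{-\alpha}e^{-t}p_t\d t$ and $p_t$ is the heat kernel. Since $\alpha<1/2$, the integral $\int(1+|y|^3)|\nabla g(y)|\d y$ is finite.

Expanding the square, and using that $\nabla g$ is odd and $\dv u=0$, we obtain
\[
4\<uz,\nabla G_\eps z\>=-\int_{\R^2}\nabla g_\eps(y)\cdot\int_{\T^2}\big(u(x)-u(x-y)\big)\,|z(x)-z(x-y)|^2\d x\d y .
\]
It remains to note that $\|z-z(\cdot-y)\|^2\le C(1+|y|^2/\eps^2)[z]_\eps^2$.
\end{proof}

\section{The lattice inequality}\label{app-lattice}

We prove Proposition \ref{prop-lattice}. For $0<\eps\le1$, write
\[
\<k\>=(\eps^{-2}+|k|^2)^{1/2},\qquad w(k)=\frac{|k|}{\<k\>},\qquad b(k)=\<k\>^{2\alpha-2}.
\]
Then $[z]_\eps^2=\sum_k w(k)^2|\hat z(k)|^2$, and the symbol of $G_\eps$ is $\eps^{2\alpha-2}b$.

We call $\beta$ admissible with constant $N$ if $\beta(k)=\psi(\<k\>^2)$ with $|\psi^{(i)}(t)|\le Nt^{\alpha-1-i}$ for $i=0,1,2$ and $t\ge\eps^{-2}$. In that case
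\[
|\beta(k)|\le N\<k\>^{2\alpha-2},\qquad|\partial_1\beta(k)|\le2N|k_1|\<k\>^{2\alpha-4},\qquad|D^2\beta(k)|\le CN\<k\>^{2\alpha-4}.
\]
The symbol $b$ is admissible with $N=2$. The symbols $b_\Lambda=b\,\chi(|\cdot|^2/\Lambda^2)$, $\Lambda\ge1/\eps$, are admissible with a constant independent of $\Lambda$.

We shall use the following inequality. For $|j|\le|k|$ and any $n\in\Z^2$,
\begin{equation}\label{minmin}
\min(|j|,|n|)\,\min(|k|,|n|)\,\<n\>^{2\alpha-2}\le\sqrt2\,w(j)\<k\>^{2\alpha}.
\end{equation}
If $\<n\>\ge\<k\>$, bound the two minima by $|j|$ and $|k|$. Otherwise, use $\min(|k|,|n|)\le\<n\>$ and $\min(|j|,|n|)\le\min(1,\eps|j|)\<n\>\le\sqrt2\,w(j)\<n\>$.

\subsection{The quadratic form in Fourier variables}

Put $\Pi(l,j)=l^\perp\cdot j/|l|$ and $T_l=-\sigma_l\cdot\nabla$. Then $T_le_j=\Pi(l,j)e_{j+l}$, the adjoint of $T_l$ is $-T_{-l}$, and
\begin{equation}\label{Pi}
\Pi(l,j)=\Pi(l,j+l),\qquad|\Pi(l,j)|\le\min(|j|,|j+l|).
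\end{equation}
We have $\E[B^l_1B^m_1]=2c_{lm}$, where $c_{lm}=\delta_{m,-l}$ in case (P) and $c_{lm}=\delta_{m,-l}-\delta_{m,-l^*}$ in case (C). Hence $L=\sum c_{lm}\theta_l\theta_mT_mT_l$. For finitely supported $\beta$, the form $\cQ_\beta$ is that of the operator
\[
\sum_{l,m}c_{lm}\theta_l\theta_m\big(\beta(\nabla)T_mT_l+T_mT_l\beta(\nabla)-2T_m\beta(\nabla)T_l\big).
\]
The terms with $m=-l$ give the multiplier $2\cD_\beta$, where
\[
\cD_\beta(k)=\sum_l\theta_l^2\,\Pi(l,k)^2\big(\beta(k+l)-\beta(k)\big).
\]

In case (C) there are also the image terms $m=-l^*=(-l_1,l_2)$. They connect $j$ to $k=j+(0,2l_2)$, with matrix element
\begin{equation}\label{image}
\begin{gathered}
I_\beta(k,j)=\sum_{l_1}\theta_l^2\,q\,\big(\beta(j)+\beta(k)-2\beta(j+l)\big),\\
q=-\Pi(l,j)\,\Pi(-l^*,k)=\frac{l_1^2j_2k_2-l_2^2k_1^2-2l_1l_2^2k_1}{|l|^2}.
\end{gathered}
\end{equation}
Here $k_1=j_1$ and $l_2=(k_2-j_2)/2\in\Z$ are fixed, and $l\neq0$. For all other pairs we put $I_\beta(k,j)=0$, and in case (P) we put $I_\beta=0$.

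Note that $I_\beta(k,j)=I_\beta(j,k)=I_\beta(k^*,j^*)$. In case (C) the function $z$ is even, so we may replace $I_\beta$ by the symmetric kernel $I^{\rm ev}_\beta(k,j)=\frac12\big(I_\beta(k,j)+I_\beta(k,j^*)\big)$. Thus
\begin{equation}\label{Q}
\cQ_\beta(z)=2\sum_k\cD_\beta(k)|\hat z(k)|^2+\sum_{k,j}I^{\rm ev}_\beta(k,j)\,\overline{\hat z(k)}\,\hat z(j).
\end{equation}
This is first an identity for trigonometric polynomials. The bounds below extend it to $L^2$ and define the right-hand side for every admissible $\beta$.

\subsection{The diagonal part}

\begin{lemma}\label{lem-diag}
If $\beta$ is admissible with constant $N$, then $|\cD_\beta|\le CN$. Moreover, there is $\eps_0>0$ such that $2\cD_b\le-\alpha^{-1}\theta^2w^2$ for $\eps\le\eps_0$.
\end{lemma}

\begin{proof}
Let $k\neq0$ and $R=\<k\>$. For $|l|\le R/2$, pair $l$ with $-l$ and use the bound on $D^2\beta$. These terms contribute at most $CNR^{2\alpha-2}\sum_{0<|l|\le R/2}|l|^{-2\alpha}\le CN$. By \eqref{Pi} and \eqref{minmin}, the others contribute at most $CNR^{2\alpha}\sum_{|l|>R/2}\theta_l^2\le CN$.

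For the second claim, consider first $\beta_0=\<\cdot\>^{-2}$. Let $e=k/|k|$ and $y=l/R$, and let $\vartheta$ be the angle between $y$ and $e$. Then
\[
\frac{\beta_0(k+l)+\beta_0(k-l)}2=\frac1{R^2}\,\frac{1+|y|^2}{(1+|y|^2)^2-4w(k)^2|y|^2\cos^2\vartheta}.
\]
The right-hand side increases when $w(k)$ is replaced by $1$. Since $\Pi(l,k)^2=|k|^2\sin^2\vartheta$, it follows that
\[
\cD_{\beta_0}(k)\le w(k)^2\sum_l\theta_l^2F_e(l/R),\qquad F_e(y)=\sin^2\vartheta\,\Big(\frac1{2|e+y|^2}+\frac1{2|e-y|^2}-1\Big),
\]
with $F_e=0$ where $\sin\vartheta=0$. As $|\sin\vartheta|\le|e\pm y|$, we have $|F_e(y)|\le C\min(1,|y|^2)$. Also, $F_e(y)$ is jointly continuous in $(e,y)$ away from $y=0,\pm e$. By dominated convergence and compactness of the circle, uniformly in $e$,
\[
\lim_{R\to\infty}R^{2\alpha}\sum_l\theta_l^2F_e(l/R)=\theta^2\int_{\R^2}\frac{F_e(y)}{|y|^{2+2\alpha}}\d y .
\]
The Fourier expansion of the Poisson kernel shows that the mean of $\sin^2\vartheta\,|e\pm y|^{-2}$ over the circle $|y|=\varrho$ is $\frac12\min(1,\varrho^{-2})$. The last integral therefore equals
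\[
\pi\int_1^\infty\varrho^{-1-2\alpha}(\varrho^{-2}-1)\d\varrho=-\frac{\pi}{2\alpha(1+\alpha)} .
\]

Finally, $b=\beta_0^{1-\alpha}$, so concavity gives $\cD_b(k)\le(1-\alpha)R^{2\alpha}\cD_{\beta_0}(k)$. Since $R\ge1/\eps$ and $\pi(1-\alpha)/(1+\alpha)>1$, the claim follows.
\end{proof}

\subsection{The image part}

The point of the next lemma is that its constant stays bounded as $\alpha\to0$.

\begin{lemma}\label{lem-image}
Let $\theta_l=\theta|l|^{-1-\alpha}$ with $0<\alpha\le1/4$, and let $\beta$ be admissible with constant $N$. There is an absolute constant $C$ such that
\[
|I^{\rm ev}_\beta(k,j)|\le CN\theta^2\,\frac{w(k)\,w(j)}{\max(1,|k_2|,|j_2|)}\,\mathbf 1_{\{k_1=j_1\}} .
\]
\end{lemma}

\begin{proof}
In this proof all constants are absolute, and we normalize $N=\theta=1$. By symmetry we may assume $0<|j|\le|k|$. With $R=\<k\>$, it suffices to prove $|I^{\rm ev}_\beta(k,j)|\le Cw(j)/R$. We have $|q|\le|j||k|$ and, for fixed $l_2$,
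\begin{equation}\label{sums}
\sum_{l_1:\,|l|\ge R/8}\theta_l^2\le CR^{-1-2\alpha},\qquad\sum_{l_1:\,0<|l|<R/8}\theta_l^2|l|^2\le CR^{1-2\alpha}.
\end{equation}
Steps 1 and 2 apply equally to $j$ and to $j^*$.

\textbf{Step 1: the terms with $|l|<R/8$.} Let $n=(j+k)/2$. Then $j=n-(0,l_2)$, $k=n+(0,l_2)$ and $j+l=n+(l_1,0)$. On the ball of radius $|l|$ around $n$ we have $\<\cdot\>\ge3R/4$. Hence
\[
\beta(j)+\beta(k)-2\beta(j+l)=-2l_1\partial_1\beta(n)+O(|l|^2R^{2\alpha-4}).
\]
After summation over $l_1$, the linear term sees only the odd part $-2l_1l_2^2k_1/|l|^2$ of $q$. Their product is at most $C|l|^2k_1^2R^{2\alpha-4}$ in absolute value, and $k_1^2\le|j||k|$. By \eqref{sums}, the total contribution is at most $C|j||k|R^{-3}\le Cw(j)/R$.

\textbf{Step 2: the terms with $|l|\ge R/8$.} By \eqref{Pi}, $|q|\le\min(|j|,|j+l|)\min(|k|,|j+l|)$. So \eqref{minmin} gives $|q\beta(j+l)|\le Cw(j)R^{2\alpha}$. The same bound is immediate for $|q\beta(k)|$, and for $|q\beta(j)|$ when $\<j\>\ge R/8$. By \eqref{sums}, these terms contribute at most $Cw(j)/R$.

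\textbf{Step 3: the term $\beta(j)$ when $\<j\><R/8$.} Here we use the symmetrization. Since $R\le\<j\>+|k_2\mp j_2|$, the numbers $t_\pm=(k_2\pm j_2)/2$ satisfy $|t_\pm|\ge7R/16$, and both have the sign of $k_2$. In particular, the sum runs over all $l_1\in\Z$. Define
\[
A_1(t)=\sum_{l_1}\frac{l_1^2}{(l_1^2+t^2)^{2+\alpha}},\qquad A_2(t)=\sum_{l_1}\frac{t^2}{(l_1^2+t^2)^{2+\alpha}} .
\]
For $|t|\ge7/16$ we have $|A_1'(t)|\le C|t|^{-2-2\alpha}$ and $A_2(t)\le C|t|^{-1-2\alpha}$. By \eqref{image}, the average of $\sum_{l_1}\theta_l^2q$ over $j$ and $j^*$ is
\begin{equation}\label{L-coef}
\frac{j_2k_2}2\big(A_1(t_-)-A_1(t_+)\big)-\frac{k_1^2}2\big(A_2(t_-)+A_2(t_+)\big)=O\big(|j|^2R^{-1-2\alpha}\big).
\end{equation}
Multiplying by $|\beta(j)|\le\<j\>^{2\alpha-2}$ gives at most $Cw(j)^2/R\le Cw(j)/R$. This completes the proof.
\end{proof}

The left-hand side of \eqref{L-coef} is also the $k$-th Fourier coefficient of $L(e_j+e_{j^*})/2$ for large $|k_2|$. It is square summable in $k_2$, so $L\phi\in L^2$ for even trigonometric polynomials $\phi$, as stated in Section \ref{sec-noise}.

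\begin{proof}[Proof of Proposition \ref{prop-lattice}]
The kernel $1/\max(1,|k_2|,|j_2|)$ is bounded on $\ell^2(\Z)$, by Schur's test with the weight $(1+|j_2|)^{-1/2}$. Apply this for each $k_1$. By Lemma \ref{lem-image}, the double sum in \eqref{Q} converges absolutely and is bounded by $C_\sharp N\theta^2[z]_\eps^2$, where $C_\sharp$ is an absolute constant.

Together with Lemma \ref{lem-diag}, this gives $|\cQ_{b_\Lambda}(z)|\le C\|z\|^2$ uniformly in $\Lambda$. The entries $\cD_{b_\Lambda}(k)$ and $I^{\rm ev}_{b_\Lambda}(k,j)$ converge to those of $b$, because $\sum_l\theta_l^2<\infty$. Dominated convergence then yields $\cQ_{b_\Lambda}(z)\to\cQ_b(z)$.

For $\eps\le\eps_0$ we have $\cQ_b(z)\le-\alpha^{-1}\theta^2[z]_\eps^2$ in case (P), and
\[
\cQ_b(z)\le-\big(\alpha^{-1}-2C_\sharp\big)\theta^2[z]_\eps^2
\]
in case (C). We set $\alpha_0=\min\{1/4,\,1/(4C_\sharp)\}$ and $c_*=\theta^2/(2\alpha)$. Since $m_{\eps,\Lambda}=\eps^{2\alpha-2}b_\Lambda$, the proposition follows.
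\end{proof}

\end{document}
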